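\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Free Products That Remember Their States]{Type III$_1$ Free Products with Small Modular Spectrum Remember Their States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a free product of ergodic states whose modular spectrum satisfies a dimension inequality, valid for many mixing states. We prove that the underlying type III$_1$ factor determines the free product state up to inner automorphisms and a change on one free component. For amenable components no such change occurs. In particular, such a free product of copies of the amenable type III$_1$ factor remembers the number of copies and each given state.
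\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Let $(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2)$ be a von Neumann algebraic free product. Ueda \cite{U11a,U11b} determined its type and computed the Sd- and $\tau$-invariants of its diffuse summand. These invariants see only a small part of the given states, and he asked how much of the states the algebra $M$ retains. The strongest answer would be that $M$ determines $\varphi$ up to inner automorphisms. Houdayer, Shlyakhtenko and Vaes \cite{HSV} proved results of this kind when the centralizer $M_\varphi$ is non-amenable; see also \cite{Is}. We study the opposite case of \emph{ergodic} states, that is, states with trivial centralizer.

For ergodic states on the amenable type III$_1$ factor $R_\infty$, Ueda \cite{U16} showed that the \emph{pair} $(M,\varphi)$ determines the free components and their states. His isomorphisms must preserve the state, however. The Kurosh type theorems of \cite{HU} need non-amenable components, and with tracial or almost periodic states amenable components are often forgotten \cite{Dy,HN,OAI}. Entropy methods \cite{HJKN} separate some free Araki--Woods factors but do not locate the state. If the $\varphi_i$ are mixing, then $\tau(M)$ is the usual topology by \cite[Theorem 3.2]{U11b}, so it distinguishes nothing.

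We replace the centralizer by a fractal property of the modular spectrum. Let $\mu$ be a finite measure in the spectral class of $\log\Delta_\varphi$ on $L^2(M)\ominus\mathbb C\xi_\varphi$. For $y\in M$ let $\Sp(y)$ be the support of the spectral measure of $y\xi_\varphi$, that is, the Arveson spectrum of $y$. Write $\underline{\dim}_B$ for lower box dimension, and $\dim_H\nu$ for the infimum of the Hausdorff dimensions of the Borel sets of positive $\nu$-measure. Our hypothesis is that there are non-zero centered $x\in M_1$, $v\in M_2$ with compact spectra, and $k\ge1$, such that
\begin{equation}\tag{D}
\underline{\dim}_B\big(\Sp(v)+\Sp(x)-\Sp(v)\big)<\dim_H\mu^{*k}.
\end{equation}
For instance, (D) holds if some power $\mu^{*k}$ is absolutely continuous and each component contains a non-zero centered element whose spectrum is compact of upper box dimension less than $1/3$. This includes a continuum of mixing quasi-free states on $R_\infty$.

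Assume (D), and let $\psi$ be the free product state of \emph{any} other decomposition of $M$ into two non-trivial ergodic components. We show that, after an inner conjugation, one of $\varphi,\psi$ is obtained by composing a state on a free component of the other with the conditional expectation (Theorem \ref{T-main}). No assumption is made on the components as algebras. If both decompositions are built from amenable algebras, then $\varphi$ and $\psi$ are unitarily conjugate (Corollary \ref{C-amen}). Thus, under (D), the theorem of \cite{U16} holds for arbitrary isomorphisms (Corollary \ref{C-kurosh}). We know of no earlier theorem that recovers a mixing free product state from the factor.

The main tool is a Bessel type inequality on the full Fock space (\S2). It is a positive commutator estimate, built on the operator form of weak monotonicity of entropy due to Lin, Kim and Hsieh \cite{LKH}. It shows that conjugating the modular orbit of a short word by a high-dimensional family of unitaries cannot give a low-dimensional family (\S3). We apply it inside an ultrapower to the deformation of Ioana, Peterson and Popa \cite{IPP} attached to the second decomposition. This produces a vector of small spectral dimension for a relative modular operator, which forces a Connes cocycle to have bounded word length. Popa's malleability argument \cite{Po} and a criterion from \cite{HSV} then finish the proof (\S\S4--5).

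All states are faithful and normal, and all algebras except ultrapowers have separable preduals. In the standard form we write $\xi\cdot y=Jy^*J\xi$, and $\xi_\chi$ is the positive vector of a state $\chi$. If $w_t=[D\chi:D\psi]_t$, then
\begin{equation}\label{E-rel}
\begin{gathered}
\Delta_{\chi,\psi}^{it}\xi=w_t\Delta_\psi^{it}\xi=(\Delta_\chi^{it}\xi)\cdot w_t,\qquad
\Delta_{\psi,\chi}^{it}\xi=J\Delta_{\chi,\psi}^{it}J\xi=(\Delta_\psi^{it}\xi)\cdot w_t^*,\\
\Delta_{\chi,\psi}^{it}(a\xi\cdot b)=\sigma^\chi_t(a)(\Delta_{\chi,\psi}^{it}\xi)\cdot\sigma_t^\psi(b).
\end{gathered}
\end{equation}
An ergodic state $\chi$ is weakly mixing: $\Delta_\chi$ has no eigenvector orthogonal to $\xi_\chi$. Its algebra is $\mathbb C$ or a type III$_1$ factor (see \cite{MV,U16}). If a unitary group has no eigenvector, neither has its tensor product with any other. Hence free products of ergodic states are ergodic.

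\section{A Bessel Inequality on the Full Fock Space}

Let $H$ be a Hilbert space and $\cF=\mathbb C\Omega\oplus\bigoplus_{m\ge1}H^{\otimes m}$. Let $\cF_{\le m}$ consist of the tensors of length at most $m$, and put $\cF_0=\bigcup_m\cF_{\le m}$. We write concatenation by juxtaposition and keep $\otimes$ for external tensor products. For $A\in\cF_0$ the operators $\ell(A)Z=AZ$ and $r(A)Z=ZA$ are bounded.

A finite family $(\xi_t)$ is \emph{$\kappa$-Bessel} if $\|\sum z_t\xi_t\|^2\le\kappa\sum|z_t|^2$, or equivalently $\sum|\xi_t\ra\la\xi_t|\le\kappa$. Let $\|(\eta_t)\|_1$ be the trace norm of the operator $z\mapsto\sum z_t\eta_t$. If $(\xi_t)$ is $\kappa$-Bessel, then
\begin{equation}\label{E-dual}
\Big|\sum_t\la\eta_t,\xi_t\ra\Big|\le\sqrt\kappa\,\|(\eta_t)\|_1 .
\end{equation}

Concatenation $\cF_0\otimes H\otimes\cF_0\to\cF_0$ is unbounded. The first lemma corrects it by two error terms.

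\begin{lemma}\label{L-theta}
Let $H$ be finite dimensional with orthonormal basis $(e_i)$. Let $P,Q$ be injective positive operators on $\cF$ that leave invariant $\mathbb C\Omega$ and $\cF_{\le m}$ for all large $m$. Assume
\[
\sum_i r(e_i)^*Pr(e_i)\le P,\qquad \sum_i\ell(e_i)^*Q\ell(e_i)\le Q,
\]
and put $G=P\otimes1\otimes Q^{-1}$. Then there are linear maps $\Theta:\cF_0\otimes H\otimes\cF_0\to\cF_0$ and $V(e),V'(e):\cF_0\to\cF_0$, the latter two linear in $e\in H$, such that
\begin{itemize}
\item[(i)] $\Theta(A\otimes e\otimes B)=AeB-(V(e)A)B-A(V'(e)B)$;
\item[(ii)] $\sum_i\|V(e_i)A\|^2\le\|A\|^2$ and $\sum_i\|V'(e_i)B\|^2\le\|B\|^2$;
\item[(iii)] $\|\Theta\zeta\|\le\sqrt{\log\rho}\,\|\zeta\|+2\rho^{-1/2}(\|G^{1/2}\zeta\|+\|G^{-1/2}\zeta\|)$ for every $\rho>1$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $\cF^+=\cF\ominus\mathbb C\Omega$ with $\cF\otimes H$ and with $H\otimes\cF$. Let $P_+,Q_+$ be the restrictions of $P,Q$ to $\cF^+$. On $\cF_0\otimes H\otimes\cF_0$ put
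\[
G_+=P_+\otimes Q^{-1},\qquad G_-=P\otimes Q_+^{-1}.
\]
For large $m$ the finite dimensional space $\cF_{\le m}\otimes H\otimes\cF_{\le m}$ is invariant under $G$ and $G_\pm$, so no domain question arises.

By hypothesis, $V_i=P^{1/2}r(e_i)P^{-1/2}$ and $V_i'=Q^{1/2}\ell(e_i)Q^{-1/2}$ satisfy $\sum V_i^*V_i\le1$ and $\sum V_i'^*V_i'\le1$. Hence $\sum V_i\otimes V_i'^*:\cF\otimes\cF^+\to\cF^+\otimes\cF$ is a contraction. Under our identifications it equals $G_+^{1/2}G_-^{-1/2}$. Thus $G_+\le G_-$; this is \cite[Lemma 1]{LKH} with its proof. The function $f(x)=x/(1+x)$ is operator monotone, so
\[
\Pi_\lambda=f(G_-/\lambda)-f(G_+/\lambda)\qquad(\lambda>0)
\]
satisfies $0\le\Pi_\lambda\le1$.

Let $\gamma:\cF_0\otimes H\otimes\cF_0\to\cF_0$ be concatenation, and let $Y\in\cF_0\cap\cF^+$. The formal adjoint $\gamma^*Y$ is the sum of all ways of marking one letter of $Y$. The sum of all ways of cutting $Y$ in two is a vector of $\cF\otimes\cF$ with two orthogonal decompositions,
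\[
Y\otimes\Omega+\gamma^*Y=\Omega\otimes Y+\gamma^*Y .
\]
Here $\gamma^*Y$ is viewed in $\cF\otimes\cF^+$ on the left and in $\cF^+\otimes\cF$ on the right. Both decompositions reduce $\Xi=f(\lambda^{-1}P\otimes Q^{-1})$. Evaluating the quadratic form of $\Xi$ on each gives
\[
\la\Pi_\lambda\gamma^*Y,\gamma^*Y\ra=\la\Xi(\Omega\otimes Y),\Omega\otimes Y\ra-\la\Xi(Y\otimes\Omega),Y\otimes\Omega\ra\le\|Y\|^2 .
\]
Therefore $\|\gamma\Pi_\lambda\zeta\|\le\|\zeta\|$ for all $\zeta$.

Put $h(x)=x/(1+x)^2$. Then $h(x)=h(1/x)\le x^{\pm1/2}$, $\int_0^\infty h(x)\,dx/x=1$ and $\int_0^\infty h(x)^2dx/x=1/6$. Define
\[
\Theta\zeta=\int_0^\infty\gamma\,\Pi_\lambda\,h(G/\lambda)\zeta\,\frac{d\lambda}\lambda .
\]
Then $\|\Theta\zeta\|\le\int\|h(G/\lambda)\zeta\|\,d\lambda/\lambda$. Cauchy--Schwarz on $[\rho^{-1},\rho]$ and the bounds $h(x)\le x^{\pm1/2}$ outside this interval give (iii).

Write $s=\frac12+i\tau$. We have $f(x)=\int_{\mathbb R}x^s(2\cosh\pi\tau)^{-1}d\tau$. The function $b(\tau)=(2\cosh\pi\tau)^{-1}\int_0^\infty x^sh(x)\,dx/x$ satisfies $\int|b|\le\pi/4$. Since $\Pi_\lambda=1-f(G_+/\lambda)-f(\lambda G_-^{-1})$, we get
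\[
\int_0^\infty\Pi_\lambda h(G/\lambda)\frac{d\lambda}\lambda=1-\int_{\mathbb R}\big(G_+^sG^{-s}+G_-^{-s}G^s\big)b(\tau)\,d\tau .
\]
The powers of $Q$ cancel in $G_+^sG^{-s}$, and those of $P$ cancel in $G_-^{-s}G^s$. So (i) holds with
\[
V(e)=\int P^sr(e)P^{-s}\,b(\tau)\,d\tau,\qquad V'(e)=\int Q^s\ell(e)Q^{-s}\,b(\tau)\,d\tau .
\]
Finally, (ii) follows from the bounds on $V_i$ and $V_i'$.
\end{proof}

\begin{proposition}\label{P-bessel}
Let $H$ be any Hilbert space, $T\ge2$ and $\kappa,L\ge1$. For $1\le t\le T$ and $1\le j\le n$ let $a_t,A_t,B_t\in\cF_0$, $e_{tj}\in H$ and $Y_{tj}\in\cF$. Assume:
\begin{itemize}
\item[(a)] $(A_t)$ is $\kappa$-Bessel, each $A_t$ has the form $\sum_sz_sa_s$ with $\sum|z_s|^2\le1$, and $(e_{tj})_j$ is $L^2$-Bessel for each $t$;
\item[(b)] all the vectors $A_t$, $B_t$, $\ell(A_t)^*a_s$, $\ell(A_t)^*Y_{tj}$, $r(B_t)^*B_s$, $r(B_t)^*Y_{tj}$ have norm at most $L$;
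\item[(c)] $\|(Y_{tj})_t\|_1\le\nu$ for each $j$.
\end{itemize}
Then, with a constant $C$ depending only on $L$,
\[
\Big|\frac1{nT}\sum_{t,j}\la Y_{tj},A_te_{tj}B_t\ra\Big|\le C\Big(\frac1{\sqrt n}+\frac{\nu\sqrt{\kappa\log T}}T\Big).
\]
\end{proposition}

\begin{proof}
The maps $\ell$ and $r$ are norm continuous on each $\cF_{\le m}$. So, after doubling $L$, we may assume by approximation that $H$ is finite dimensional. Adjoin a new unit vector $e_0\perp H$, and replace $a_t,A_t,B_t,Y_{tj}$ by $e_0a_t,e_0A_t,B_te_0,e_0Y_{tj}e_0$. This changes neither the hypotheses nor the conclusion.

Let $d$ be the dimension of the enlarged $H$, and let $1_m$ be the projection onto $H^{\otimes m}$. Let $p$ run over all words, including the empty one, in an orthonormal basis containing $e_0$. Put
\begin{align*}
P&=\sum_{s,p}|r(p)^*a_s\ra\la r(p)^*a_s|+\sum_{m\ge0}(2d)^{-m}1_m,\\
Q&=\sum_{s,p}|\ell(p)^*B_s\ra\la\ell(p)^*B_s|+\sum_{m\ge0}(2d)^{-m}1_m .
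\end{align*}
Because of $e_0$, each $r(p)^*a_s$ and each $\ell(p)^*B_s$ lies in $\mathbb C\Omega$ or in $\cF^+$. The operation $\sum_i r(e_i)^*(\,\cdot\,)r(e_i)$ deletes the terms with empty $p$ from the first sum in $P$, and halves the second sum. The same applies to $Q$, so Lemma \ref{L-theta} is available.

By (a), $|A_t\ra\la A_t|\le P$, so $\|P^{-1/2}A_t\|\le1$. By (b),
\[
\la PA_t,A_t\ra\le\sum_s\|\ell(A_t)^*a_s\|^2+\|A_t\|^2\le(T+1)L^2 .
\]
The same two bounds hold for $Q$ and $B_t$. Fix $j$, and let $\zeta=\sum_tz_tA_t\otimes e_{tj}\otimes B_t$ with $\sum|z_t|^2=1$. Then $\|G^{\pm1/2}\zeta\|\le2L^2T$. Also $\|\zeta\|\le L^2\sqrt\kappa$, because $(A_t)$ is $\kappa$-Bessel. So (iii) with $\rho=T^2$ shows that $(\Theta(A_t\otimes e_{tj}\otimes B_t))_t$ is $C\kappa\log T$-Bessel. By \eqref{E-dual},
\[
\Big|\sum_t\la Y_{tj},\Theta(A_t\otimes e_{tj}\otimes B_t)\ra\Big|\le C\nu\sqrt{\kappa\log T}.
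\]
By (i) and (b), removing $\Theta$ changes the term with indices $t,j$ by at most $L\|V(e_{tj})A_t\|+L\|V'(e_{tj})B_t\|$. By (ii) and (a), the average of this over $j$ is at most $2L^3/\sqrt n$.
\end{proof}

\section{Modular Orbits of Words of Length Three}

In this section $(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2)$ with both $\varphi_i$ ergodic, and $\sigma=\sigma^\varphi$. Put $H_i=L^2(M_i)\ominus\mathbb C\xi_{\varphi_i}$ and $H=H_1\oplus H_2$. Then $L^2(M)$ is the subspace of $\cF$ spanned by the alternating tensors, and $\xi_\varphi=\Omega$. The operators $\Delta=\Delta_\varphi$, $J$ and $F=J\Delta^{-1/2}$ act letter by letter, the last two reversing the order. We extend them to $\cF$ by the same rule.

Let $q_i$ be the projection onto the alternating words that end in $H_i$. The \emph{spectrum} of a vector is the support of its spectral measure for $\log\Delta$. For $g\in L^1(\mathbb R)$ put $\sigma_g(y)=\int g(t)\sigma_t(y)\,dt$, so that $\sigma_g(y)\Omega=\hat g(\log\Delta)y\Omega$.

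The next lemma is the easy half of Nehari's theorem in this setting; compare \cite{RX}.

\begin{lemma}\label{L-hankel}
Let $y\in M$ and $A,Z\in\cF_0\cap L^2(M)$, with $Z$ in the domain of $F$. If $q_iA=A$ and $q_iZ=0$, then
\begin{equation}\label{E-hankel}
\la y\Omega,A(FZ)\ra=\la yZ,A\ra .
\end{equation}
If $y\Omega$ and $A\in\cF_0$ have spectra in $[-R,R]$, then $\ell(A)^*y\Omega$ and $r(A)^*y\Omega$ have norm at most $2e^R\|y\|\|A\|$.
\end{lemma}

\begin{proof}
By continuity we may take a reduced word $y=y_1\cdots y_m$ and an elementary tensor $Z=z_1\cdots z_l$. In the expansion of $yZ$, a word ending in $H_i$ arises only when all letters of $Z$ are cancelled. The coefficient is then
\[
\prod_j\la z_j,y_{m+1-j}^*\Omega\ra=\prod_j\la y_{m+1-j}\Omega,Fz_j\ra,
\]
and the remaining word is $y_1\cdots y_{m-l}\Omega$. This proves \eqref{E-hankel}.

For general $A,B\in\cF_0$, only alternating tensors contribute to $\la y\Omega,AB\ra$. Splitting $A$ into $q_1A$, $q_2A$ and a multiple of $\Omega$, we obtain
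\[
|\la y\Omega,AB\ra|\le2\|y\|\|A\|\|\Delta^{-1/2}B\| .
\]
This gives the bound for $r$. To bound $\ell(A)^*y\Omega$, it suffices to test against vectors $B$ with spectrum in $[-2R,2R]$.
\end{proof}

Call a finite measure $m$ on $\mathbb R$ \emph{$d$-Frostman} if its support is bounded and $m(I)\le\mathrm{const}\,|I|^d$ for all intervals $I$.

\begin{lemma}\label{L-fourier}
The following hold with constants $C$ independent of $T\ge2$ and $t_0$.
\begin{itemize}
\item[(1)] If $\zeta$ has a $d$-Frostman spectral measure for a unitary group $U$, then $(U_{t_0+t}\zeta)_{1\le t\le T}$ is $CT^{1-d}$-Bessel.
\item[(2)] Let $y\in M$ have compact spectrum, and let $N_T$ be the least number of intervals of length $1/T$ that cover it. Then, for every $*$-representation $\pi$ of $M$ and every unit vector $\xi$,
\[
\|(\pi(\sigma_t(y))\xi)_{1\le t\le T}\|_1\le C\sqrt{TN_T\log T}.
\]
\end{itemize}
\end{lemma}

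\begin{proof}
(1) Put $p(\lambda)=\sum_{t\le T}z_te^{it\lambda}$ and cut the support into intervals $I$ of length $1/T$. The large sieve inequality gives $\sum_I\sup_I|p|^2\le CT\sum|z_t|^2$. Multiply by the bound $CT^{-d}$ for the measure of each $I$.

(2) Take $\beta\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Put $y_{l,m}=\sigma_g(y)$, where $\hat g(\lambda)=(T\lambda-l)^m\beta(T\lambda-l)$. Then $\|y_{l,m}\|\le C(m+1)^2$, and $y_{l,m}=0$ except for at most $3N_T\le CT$ values of $l$. Moreover
\[
\sigma_t(y)=\sum_{l,m}e^{itl/T}\frac{(it/T)^m}{m!}\,y_{l,m}.
\]
Truncate at $m\le C\log T$. Then $\sigma_1(y),\dots,\sigma_T(y)$ lie within $1/T$, in operator norm, of a subspace of dimension at most $CN_T\log T$. The claim follows, since the trace norm is at most the square root of the rank times the Hilbert--Schmidt norm.
\end{proof}

Let $M^\omega$ be the Ocneanu ultrapower with the state $\varphi^\omega$, and keep the symbols $\Omega$ and $\sigma$ for it. Both $\sigma_t$ and $\sigma_g$ act termwise on representing sequences \cite[\S4]{AH}. From now on $g$ is the Fej\'er kernel, with $\hat g(\lambda)=\max(0,1-|\lambda|)$.

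\begin{proposition}\label{P-words}
Let $x\in M_1$ and $v\in M_2$ be non-zero, centered and of compact spectrum. There are $\delta>0$ and $t_1,\dots,t_n\in\mathbb R$ such that the following holds with
\[
v_i=\sigma_{t_i}(v),\qquad X_{ij}=v_i\sigma_{t_j}(x)v_i^* .
\]
Let $T\ge2$ and $\kappa\ge1$. For $1\le t\le T$ let $c_t,y_{tij}\in M^\omega$, with $\|c_t\|\le1$ and $\|y_{tij}\|\le\|v\|^2\|x\|$. Assume:
\begin{itemize}
\item[(a)] $\|(\sigma_g(c_t)-c_t)\Omega\|<\delta$ and $\|(c_t^*y_{tij}c_t-\sigma_t(X_{ij}))\Omega\|<\delta$;
\item[(b)] for each $i$ there is a $\kappa$-Bessel family $(\eta_t)$ with $\|c_t\sigma_t(v_i)\Omega-\eta_t\|<\delta$;
\item[(c)] $\|(y_{tij}\Omega)_t\|_1<\nu$ for all $i,j$.
\end{itemize}
Then $\nu\sqrt{\kappa\log T}\ge\delta^2T$.
\end{proposition}

\begin{proof}
The hypotheses involve only finitely many inner products. Passing to representing sequences and replacing $\kappa$ by $2\kappa$, we may assume that $c_t,y_{tij}\in M$ and $\eta_t\in L^2(M)$. We fix $n$ and $\delta<1$ at the end. All constants, including the $O$-constants, depend only on $x$ and $v$.

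Since $v$ has compact spectrum, there is $v'\in JM_2J$ with $v'\Omega=v\Omega$. By weak mixing, we can choose $t_1,\dots,t_n$ so that the families $(\Delta^{it_j}\Delta^{1/2}x\Omega)_j$ and $(\Delta^{it_j}v'^*\Omega)_j$ are $C$-Bessel.

\emph{Choice of $i$.} Write $L^2(M)=(1-q_2)L^2(M)\otimes L^2(M_2)$. The operator $(1-q_2)v'$ pairs the second factor with $v'^*\Omega$. Since $c_t\sigma_t(v_i)\Omega=\Delta^{i(t+t_i)}v'\Delta^{-i(t+t_i)}c_t\Omega$, we get
\[
\sum_i\|(1-q_2)c_t\sigma_t(v_i)\Omega\|^2\le C\qquad\text{for every }t.
\]
Fix an $i$ for which the average over $t$ of the $i$-th term is at most $C/n$. Put $\varepsilon=\delta+n^{-1/2}$ and $\xi_t=c_t\sigma_t(v_i)\Omega$.

\emph{The test vectors.} By Kaplansky's theorem, choose contractions $z_t$ in the algebraic free product with $\|(z_t-c_t)\Omega\|<\delta$. Put
\[
b_t=\sigma_g(z_t)\sigma_t(v_i),\qquad a_t=q_2b_t\Omega\in\cF_0 .
\]
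The $b_t$ are uniformly bounded and have spectra in a fixed interval. By (a), $\|b_t\Omega-\xi_t\|\le C\delta$. Hence $\frac1T\sum_t\|a_t-\xi_t\|^2\le C\varepsilon^2$.

Let $E$ be the spectral projection of $\sum_t|a_t\ra\la a_t|$ for $(\kappa/\delta^2,\infty)$, and put $A_t=(1-E)a_t$. The family $(A_t)$ is $\kappa/\delta^2$-Bessel. Each $A_t$ is a combination of the $a_s$ whose coefficient vector has norm at most $1$, namely a column of a spectral projection of the Gram matrix. The rank of $E$ is at most $CT\delta^2/\kappa$, so $\sum_t\|E\eta_t\|^2\le CT\delta^2$. By (b),
\[
\frac1T\sum_t\|A_t-\xi_t\|^2\le C\varepsilon^2 .
\]
Put
\[
x_{tj}=\sigma_{t+t_j}(x),\qquad e_{tj}=\Delta^{1/2}x_{tj}\Omega,\qquad B_t=Fa_t .
\]
All the vectors $A_te_{tj}B_t$ have spectra in a fixed interval. Take $g_1$ with $\hat g_1\in C_c^\infty$ equal to $1$ on that interval, and put $Y_{tj}=\sigma_{g_1}(y_{tij})\Omega$. Then $\|(Y_{tj})_t\|_1\le C\nu$.

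We check (b) of Proposition \ref{P-bessel}. We have $B_t=Jq_2J\Delta b_t^*\Omega$, and $\Delta b_t^*\Omega=b_t'\Omega$ for uniformly bounded $b_t'\in M$ with spectra in a fixed interval. For $\xi\in L^2(M)$,
\[
\ell(A)^*q_2\xi=q_2\ell(A)^*\xi+\la q_2\xi,A\ra\Omega,
\]
and symmetrically for $r$ and $Jq_2J$. So Lemma \ref{L-hankel} gives all the required bounds. Therefore
\begin{equation}\label{E-upper}
\Big|\frac1{nT}\sum_{t,j}\la Y_{tj},A_te_{tj}B_t\ra\Big|\le C\Big(\frac1{\sqrt n}+\frac{\nu\sqrt{\kappa\log T}}{\delta T}\Big).
\end{equation}

\emph{The left-hand side.} Since $a_t$ ends in $H_2$, we have $Jx_{tj}Ja_t=a_t(Fe_{tj})$. This vector ends in $H_1$, and its image under $F$ is $e_{tj}B_t$. By \eqref{E-hankel} and the choice of $g_1$,
\[
\la Y_{tj},A_te_{tj}B_t\ra=\la y_{tij}Jx_{tj}Ja_t,A_t\ra .
\]
Replacing $a_t$ and $A_t$ by $\xi_t$ costs $O(\varepsilon)$ on average. By (a), and because $\sigma_t(v_i)\Omega$ is right bounded, the result is within $O(\delta)$ of
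\[
\la\sigma_t(X_{ij})Jx_{tj}J\sigma_t(v_i)\Omega,\sigma_t(v_i)\Omega\ra=\varphi(v^*v)^2\,\|\Delta^{1/4}x^*\Omega\|^2=:\beta_0>0 .
\]
Here we used $Jx\Omega=\Delta^{1/2}x^*\Omega$ and the freeness identity $\varphi(hy_1hy_2)=\varphi(h)^2\varphi(y_1y_2)$, valid for $h\in M_2$ and centered $y_1,y_2\in M_1$.

Thus \eqref{E-upper} gives $\beta_0-C\varepsilon\le C\nu\sqrt{\kappa\log T}/(\delta T)$. Take $n$ large and $\delta$ small.
\end{proof}

\section{Connes Cocycles of Bounded Length}

Let $(N,\psi)=(N_1,\psi_1)\star(N_2,\psi_2)$ be any free product, with $\Omega=\xi_\psi$ and $\sigma=\sigma^\psi$. Let $p_m$ be the projection of $L^2(N)$ onto the words of length at most $m$. By \cite{RX} it is induced by a bounded normal map $\Phi_m:N\to N$.

Let $\chi$ be another state on $N$, and put
\[
w_t=[D\chi:D\psi]_t,\qquad W_t=\Delta_{\chi,\psi}^{it}=w_t\Delta_\psi^{it}.
\]
A bounded function $f\ge0$ \emph{vanishes in the mean} if $\frac1{2T}\int_{-T}^Tf\to0$. We say that $\chi$ has \emph{bounded length} if, for some $m$, the function $\|p_mw_t\Omega\|$ does not vanish in the mean.

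We will use the following approximation. For $a\in N$ and $\zeta\in L^2(N)$, the function $aW_t\zeta$ is a uniform limit of functions
\begin{equation}\label{E-approx}
a_0W_t(\Omega\cdot b_0)=a_0w_t\Omega\cdot\sigma_t(b_0),
\end{equation}
with $a_0,b_0$ in the algebraic free product. Indeed, $\|(a-a_0)W_t\zeta\|=\|\sigma^\chi_{-t}(a-a_0)\zeta\|$. This tends to $0$ uniformly in $t$ when $a_0\to a$ strongly and boundedly, because $\chi$ is $\sigma^\chi$-invariant.

\begin{lemma}\label{L-length}
Let $\psi'$ be a state with $w_t'=[D\psi':D\psi]_t\in N_1$ for all $t$. Suppose that there are $\xi\ne0$ and $m$ such that
\[
\la\xi\cdot y,\Delta_{\chi,\psi'}^{is}\xi\ra=0
\]
for all $s\in\mathbb R$ and all reduced words $y$ of length greater than $m$. Then $\chi$ has bounded length.
\end{lemma}

\begin{proof}
Take the polar decomposition $\xi=V|\xi|$, and put $\eta=\xi\cdot V^*$. Then $\eta$ is a non-zero vector in the positive cone, and $\xi=\eta\cdot V$. Put
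\[
c_s=[D\chi:D\psi']_s,\qquad z_s=V^*c_s\sigma_s^{\psi'}(V)=V^*w_s\sigma_s(V)w_s'^*.
\]
By \eqref{E-rel},
\[
\xi\cdot z_s=\eta\cdot c_s\sigma_s^{\psi'}(V),\qquad \Delta_{\chi,\psi'}^{is}\xi=(\Delta_\chi^{is}\eta)\cdot c_s\sigma^{\psi'}_s(V).
\]
Since $\eta\cdot VV^*=\eta$, the inner product of these two vectors is $\la\eta,\Delta_\chi^{is}\eta\ra$. Its mean is at least $\la\eta,\xi_\chi\ra^2>0$.

By hypothesis and normality, the inner product is unchanged if $z_s$ is replaced by $\Phi_m(z_s)$. So $\|\Phi_m(z_s)^*J\xi\|$ does not vanish in the mean. As $\Phi_m(z_s)$ is bounded and $\Omega$ is separating, neither does
\[
\|\Phi_m(z_s)^*\Omega\|=\|p_mw_s'\sigma_s(V^*)w_s^*V\Omega\|\le\|p_{m+1}V^*W_{-s}V\Omega\| .
\]
Now apply \eqref{E-approx}. Multiplication by $a_0$ and by $\sigma_t(b_0)$ changes lengths by a bounded amount, so $\chi$ has bounded length.
\end{proof}

We next recall the deformation of \cite{IPP}, with a single unitary. Let $(\tilde N,\tilde\psi)=(N,\psi)\star L(\mathbb Z)$, where $L(\mathbb Z)$ carries its trace and is generated by a Haar unitary $u$. Define $u^\varepsilon$ by the principal branch of the logarithm. For $0<\varepsilon<1$ its trace $\sin(\pi\varepsilon)/(\pi\varepsilon)$ lies in $(0,1)$.

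Let $\alpha_\varepsilon$ be the automorphism of $\tilde N$ that fixes $N_1$ and $u$ and equals $\Ad u^\varepsilon$ on $N_2$. This is a continuous one-parameter group preserving $\tilde\psi$. Put $\tilde\chi=\chi\circ E_N$, so that
\[
[D(\tilde\chi\circ\alpha_\varepsilon^{-1}):D\tilde\psi]_t=\alpha_\varepsilon(w_t).
\]

\begin{lemma}\label{L-deform}
Let $0<\varepsilon<1$.
\begin{itemize}
\item[(1)] For each $m$ there is $c>0$ with $\la\alpha_\varepsilon(y)\Omega,y\Omega\ra\ge c\|p_my\Omega\|^2$ for all $y\in N$.
\item[(2)] If $\tilde\chi\circ\alpha_\varepsilon^{-1}$ has bounded length in $N\star L(\mathbb Z)$, then $\chi$ has bounded length in $N_1\star N_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Applying $\alpha_\varepsilon$ to a reduced word of length $l$ inserts between $l-1$ and $l+1$ factors $u^{\pm\varepsilon}$, no two of them adjacent. Expand each factor into its trace $\varrho$ and its centered part. The resulting terms are mutually orthogonal reduced words in $N_1\star N_2\star L(\mathbb Z)$. Deleting the $L(\mathbb Z)$-letters from any of them returns the original word.

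The only term in $N$ is a multiple of the original word, with coefficient at least $\varrho^{l+1}$. This gives (1).

The number of centered factors has a binomial distribution with at least $l-1$ trials and success probability $1-\varrho^2$. Let $\tilde p_m$ be the length projections of $N\star L(\mathbb Z)$. It follows that $\|\tilde p_m\alpha_\varepsilon(1-p_l)\|\to0$ as $l\to\infty$, as operators on $L^2(N)$. This gives (2).
\end{proof}

We need the following form of \cite[Theorem 3.1]{HSV}. Let $P\subset N$ be the range of a $\psi$-preserving conditional expectation $E_P$, with Jones projection $e_P$.
\begin{itemize}
\item[($*$)] If $\|e_PaW_t\zeta\|$ does not vanish in the mean for some $a\in N$ and $\zeta\in L^2(N)$, then there are a faithful $\theta\in P_*^+$ and a partial isometry $V\neq0$ such that $V^*V\in N_\chi$, $VV^*\in N_{\theta\circ E_P}$ and $\chi(V^*V\,\cdot\,)=\theta\circ E_P(V\cdot V^*)$.
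\end{itemize}
The hypothesis of ($*$) is the averaged form of the inequality claimed at the start of the proof in \cite{HSV}, with $t$ replaced by $-t$. That inequality is used there only to find a non-zero fixed point in a $\sigma$-weakly closed convex hull. A cluster point of Ces\`aro means serves the same purpose.

\begin{proposition}\label{P-conj}
Assume that $N_1,N_2\ne\mathbb C$ and that $\psi_1,\psi_2,\chi$ are ergodic. If $\chi$ has bounded length, then $\chi=\theta\circ E_{N_j}\circ\Ad U$ for some $j$, some state $\theta$ on $N_j$ and some unitary $U\in N$.
\end{proposition}

\begin{proof}
Suppose first that $W$ has an eigenvector, with eigenvalue $\lambda^{it}$. Averaging $\lambda^{-it}w_t\sigma_t(y)$ for a suitable $y$ gives $V\ne0$ with $w_t\sigma_t(V)=\lambda^{it}V$. Then $VV^*\in N_\chi$ and $V^*V\in N_\psi$ are scalars. So $\chi$ is unitarily conjugate to $\psi=\psi_1\circ E_{N_1}$.

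Assume now that $W$ has no eigenvector. We have
\[
L^2(\tilde N)\ominus L^2(N)=L^2(N)\otimes\cK\otimes L^2(N),
\]
where $\cK$ is spanned by the words beginning and ending in $L(\mathbb Z)$. The modular group of $\tilde\chi$ acts on this space as a tensor product with first factor $W$. Hence $\tilde\chi$ is ergodic.

The next step is Popa's doubling argument \cite{Po}. Put $\alpha=\alpha_{1/2}$. By Lemma \ref{L-deform} (1),
\[
\tilde\psi(w_t\alpha(w_t)^*)=\la\alpha(w_{-t})\Omega,w_{-t}\Omega\ra\ge c\|p_mw_{-t}\Omega\|^2 .
\]
So the Ces\`aro means of $w_t\alpha(w_t)^*$ have a non-zero $\sigma$-weak cluster point $V_1$. It satisfies $w_t\sigma_t(V_1)=V_1\alpha(w_t)$. Since $\tilde\chi$ and $\tilde\chi\circ\alpha^{-1}$ are ergodic, we may rescale $V_1$ to be unitary. Then $V=V_1\alpha(V_1)$ satisfies
\[
V^*w_t\sigma_t(V)=\alpha_1(w_t)\in N^\flat:=N_1\vee uN_2u^* .
\]
Thus $\|e_{N^\flat}V^*W_tV\Omega\|=1$ for all $t$, where $W_t$ now acts on $L^2(\tilde N)$.

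Apply \eqref{E-approx} in $\tilde N$. We find $a,b\in N$ and reduced words $Y,Z$ of $N\star L(\mathbb Z)$ such that
\[
\big\|e_{N^\flat}\big(Y\zeta_t\cdot\sigma_t(Z)\big)\big\|,\qquad\text{where }\zeta_t=aW_t(\Omega\cdot b)\in L^2(N),
\]
does not vanish in the mean. Here $Y$ is empty or ends in $L(\mathbb Z)$, and $Z$ is empty or begins in $L(\mathbb Z)$.

The space $L^2(N^\flat)$ is spanned by words in which an $L(\mathbb Z)$-letter separates any two letters from $N_1\cup N_2$. Hence $(1-p_1)\zeta_t$ contributes nothing to the last expression. Therefore $\|e_{N_j}\zeta_t\|$ does not vanish in the mean for some $j$. By ($*$) and the ergodicity of $\chi$, there are $\theta_0$ and an isometry $V_0$ with $\chi=\theta_0\circ E_{N_j}(V_0\cdot V_0^*)$, such that $V_0V_0^*$ lies in the centralizer of $\theta_0\circ E_{N_j}$.

That centralizer is contained in $N_j$. Indeed, $L^2(N)\ominus L^2(N_j)=L^2(N_j)\otimes\cK'\otimes L^2(N_j)$, and the modular group acts on $\cK'$ by $\Delta_\psi^{it}$, which has no eigenvector there. As $N_j$ is a type III factor, there is an isometry $S\in N_j$ with $SS^*=V_0V_0^*$. Take $U=S^*V_0$ and $\theta=\theta_0(S\cdot S^*)$.
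\end{proof}

\section{Rigidity of the Free Product State}

Fix $0<d\le1$. Given a one-parameter unitary group, call a vector \emph{thin} if its spectral measure is carried by a set of Hausdorff dimension less than $d$. Call it \emph{thick} if its spectral measure vanishes on all such sets. If there is no non-zero thin vector, then every vector is thick.

The spectral measure of a thick vector has lower local dimension at least $d$ almost everywhere. So, for each $d_1<d$, a thick vector is a limit of vectors with $d_1$-Frostman spectral measures.

\begin{lemma}\label{L-thin}
Let $U$ and $U'$ be unitary groups on Hilbert spaces $\cK$ and $\cK'$. Let $\pi:\cK\to\cL\otimes\cK'$ be any contraction, and put $R(\zeta)=(1\otimes\la\,\cdot\,,\zeta\ra)\pi$. If $\xi\in\cK$ is thin and $\zeta\in\cK'$ is thick, then
\[
\lim_{T\to\infty}\frac1T\sum_{t=1}^T\|R(U_t'\zeta)U_t\xi\|^2=0 .
\]
\end{lemma}

\begin{proof}
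Write $[\xi]$ for the square root of the corresponding upper limit. It is a seminorm, and $[\xi]\le\|\zeta\|\|\xi\|$. Let $\xi$ be carried by a set $E$ with $\dim_HE<d_1<d$. By approximation we may assume that $\zeta$ is $d_1$-Frostman.

Let $I=[\lambda,\lambda+1/T)$ be a dyadic interval with $T\ge2$, and let $\xi_I$ be the corresponding spectral component of $\xi$. For $1\le t\le T$, Taylor expansion gives
\[
U_{t_0+t}\xi_I=e^{it\lambda}\sum_m\frac{(it/T)^m}{m!}\,\eta_m,
\]
where $\eta_m$ does not depend on $t$ and $\|\eta_m\|\le\|\xi_I\|$. By Lemma \ref{L-fourier} (1),
\[
\frac1T\sum_{t=1}^T\|R(U'_{t_0+t}\zeta)\eta\|^2\le CT^{-d_1}\|\eta\|^2\qquad\text{for every }\eta .
\]
Averaging over consecutive blocks of $T$ times, we get $[\xi_I]\le C|I|^{d_1/2}\|\xi_I\|$.

If disjoint dyadic intervals $I$ cover $E$, it follows that $[\xi]\le C(\sum|I|^{d_1})^{1/2}\|\xi\|$. The sum can be made arbitrarily small.
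\end{proof}

The next lemma is a simple case of free independence in ultrapowers; compare \cite{HI}.

\begin{lemma}\label{L-free}
Let $(M,\psi)=(N_1,\psi_1)\star(N_2,\psi_2)$ with $N_j\ne\mathbb C$ and $\psi_j$ ergodic. Then the centralizer of $\psi^\omega$ contains a Haar unitary $u$ that is free from $M$.
\end{lemma}

\begin{proof}
The algebras $N_1^\omega$ and $N_2^\omega$ are free in $(M^\omega,\psi^\omega)$ by \cite[Proposition 4]{U03}. Since $N_j$ is of type III$_1$, the centralizer of $\psi_j^\omega$ is a type II$_1$ factor \cite[Proposition 4.24]{AH}. So it contains a Haar unitary $u_j$.

The canonical conditional expectation of $u_1$ onto $N_1$ is $\sigma^{\psi_1}$-invariant, hence zero. Thus $u_1^*y$ and $yu_1$ are centered for all $y\in N_1$, and $u_1^*yu_1$ is centered whenever $y$ is. Consequently, for each reduced word $y$ of $M$, the element $u_1^*yu_1$ is a reduced word of $N_1^\omega\star N_2^\omega$ that begins and ends in $N_1^\omega$. So $u_2$ is free from $u_1^*Mu_1$. Take $u=u_1u_2u_1^*$.
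\end{proof}

We can now prove our main result.

\begin{theorem}\label{T-main}
Let a von Neumann algebra $M$ have two free product decompositions
\[
(M,\varphi)=(M_1,\varphi_1)\star(M_2,\varphi_2),\qquad(M,\psi)=(N_1,\psi_1)\star(N_2,\psi_2),
\]
in which all four components differ from $\mathbb C$ and all four states are ergodic. Assume that the first decomposition satisfies {\rm(D)}. Then there is a unitary $U\in M$ such that one of the following holds:
\begin{itemize}
\item[(I)] $\psi=\theta\circ E_{M_i}\circ\Ad U$ for some $i$ and some state $\theta$ on $M_i$;
\item[(II)] $\varphi=\theta\circ E_{N_j}\circ\Ad U$ for some $j$ and some state $\theta$ on $N_j$.
\end{itemize}
Here $E_{M_i}$ is the $\varphi$-preserving and $E_{N_j}$ the $\psi$-preserving conditional expectation.
\end{theorem}

\begin{proof}
Take $x,v,k$ as in (D). Put $K=\Sp(v)+\Sp(x)-\Sp(v)$, and define thin and thick vectors with $d=\dim_H\mu^{*k}$.

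\smallskip
\emph{Case 1: $U_t=\Delta_{\psi,\varphi}^{it}$ has a non-zero thin vector $\xi$.} We use the Fock space notation of \S3. Let $y=y_1\cdots y_m$ be a reduced word of $M_1\star M_2$ with $m\ge2k$. For all $s,t$,
\begin{equation}\label{E-stat}
\la\xi\cdot y,U_s\xi\ra=\la U_t\xi\cdot\sigma^\varphi_t(y),U_tU_s\xi\ra .
\end{equation}
Right multiplication by a centered letter is a sum of three operators: one removes the last letter, one acts on it, and one appends a letter. In the product for $y$, each non-zero term first removes some letters, then acts on at most one, and then appends the rest. So it either starts with $k$ removals or ends with $k$ appendings.

The right side of \eqref{E-stat} is therefore bounded by a constant times a finite sum of terms
\[
\|r(\Delta^{it}\zeta)^*U_t\xi\|\qquad\text{and}\qquad\|r(\Delta^{it}\zeta)^*U_tU_s\xi\|,
\]
with fixed $\zeta\in H^{\otimes k}$. The spectral measure of such a $\zeta$ is absolutely continuous with respect to $\mu^{*k}$, so $\zeta$ is thick. Averaging over $t$ and using Lemma \ref{L-thin}, we see that \eqref{E-stat} vanishes.

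By Lemma \ref{L-length}, the state $\psi$ has bounded length in $M_1\star M_2$. Proposition \ref{P-conj} gives (I).

\smallskip
\emph{Case 2: every vector is thick for $\Delta_{\psi,\varphi}^{it}$.} Take $u$ from Lemma \ref{L-free}, and put
\[
\tilde M=M\vee\{u\}''=(M,\psi)\star L(\mathbb Z)\subset M^\omega .
\]
Put $w_t=[D\varphi:D\psi]_t=[D\varphi^\omega:D\psi^\omega]_t$. The algebra $\tilde M$ is invariant under the modular group of $\psi^\omega$, hence under that of $\varphi^\omega$. The restriction of $\varphi^\omega$ to $\tilde M$ is $\tilde\varphi=\varphi\circ E_M$.

Let $\alpha_\varepsilon$ be the deformation of \S4 for the decomposition $N_1\star N_2$. Put
\[
\varphi'=\tilde\varphi\circ\alpha_\varepsilon^{-1},\qquad c_t=[D\varphi':D\tilde\varphi]_t,\qquad U_t=\Delta_{\varphi',\tilde\varphi}^{it}.
\]

\emph{Step 1: for small $\varepsilon>0$ the group $U$ has a non-zero thin vector.} Let $\delta,v_i,X_{ij}$ be given by Proposition \ref{P-words}, and write $\Omega=\xi_{\tilde\varphi}$. Put
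\[
y_{tij}=\alpha_\varepsilon(\sigma_t^\varphi(X_{ij}))=c_t\,\sigma_t^{\tilde\varphi}(\alpha_\varepsilon(X_{ij}))\,c_t^* .
\]
Then $\|(c_t^*y_{tij}c_t-\sigma^\varphi_t(X_{ij}))\Omega\|=\|(\alpha_\varepsilon(X_{ij})-X_{ij})\Omega\|$. This does not depend on $t$ and tends to $0$ with $\varepsilon$.

Next, $\tilde\varphi(c_t^*\cdot c_t)=\tilde\varphi\circ\sigma^{\varphi'}_{-t}$ is within $2\|\varphi'-\tilde\varphi\|$ of $\tilde\varphi$. The Powers--St\o rmer inequality gives
\[
\|(\Delta_{\tilde\varphi}^{1/2}-1)c_t\Omega\|^2=\|c_tJc_tJ\Omega-\Omega\|^2\le2\|\varphi'-\tilde\varphi\| .
\]
Also $|1-\hat g(\lambda)|\le3|e^{\lambda/2}-1|$. So we can fix $0<\varepsilon<1$ such that (a) of Proposition \ref{P-words} holds for all $t$ at once.

Suppose that every vector is thick for $U$, and choose $d_1$ with $\underline{\dim}_BK<d_1<d$. Each $v_i\Omega$ is within $\delta$ of a $d_1$-Frostman vector, and $c_t\sigma^\varphi_t(v_i)\Omega=U_t(v_i\Omega)$. By Lemma \ref{L-fourier} (1), condition (b) holds with $\kappa=CT^{1-d_1}$.

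We have $\Sp(X_{ij})\subset K$. By Lemma \ref{L-fourier} (2), condition (c) holds with $\nu=C\sqrt{TN_T\log T}$, where $N_T$ is the covering number of $K$ at scale $1/T$. Proposition \ref{P-words} now yields
\[
N_T\ge C^{-1}T^{d_1}/(\log T)^2\qquad\text{for all }T\ge2 .
\]
This contradicts $\underline{\dim}_BK<d_1$. So $U$ has a thin vector $\xi\ne0$.

\emph{Step 2: $\la\xi\cdot y,U_s\xi\ra=0$ for every reduced word $y$ of $M\star L(\mathbb Z)$ of length greater than $1$.} Write $y=aZb$, where $a,b\in M$ and $Z$ is a reduced word beginning and ending in $L(\mathbb Z)$. Then $\sigma_t^{\tilde\varphi}(y)=a_tZ_tb_t$, with
\[
a_t=w_t\sigma_t^\psi(a),\qquad Z_t=\sigma^{\tilde\psi}_t(Z),\qquad b_t=\sigma^\psi_t(b)w_t^* .
\]
Decompose $L^2(\tilde M)=\cL\otimes L^2(M)$, where $\cL$ is spanned by the empty word and the words ending in $L(\mathbb Z)$. Let $R(\zeta)$ pair the second factor with $\zeta$. By \eqref{E-rel},
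\[
\zeta_t:=\xi_\psi\cdot a_t^*=\Delta_{\psi,\varphi}^{it}(\xi_\psi\cdot a^*),\qquad
\zeta'_t:=\xi_\psi\cdot b_t=\Delta_{\psi,\varphi}^{it}(\xi_\psi\cdot b).
\]
Both are orbits of thick vectors, by the assumption of Case 2.

The component of $U_t\xi\cdot a_t$ in $\cL\otimes\xi_\psi$ has norm $\|R(\zeta_t)U_t\xi\|$. The complementary component ends in a centered letter of $M$. Multiplying it on the right by $Z_t$ therefore gives a vector in $\cL\otimes\xi_\psi$. Multiplying further by $b_t$ gives a vector in $\cL\otimes\zeta_t'$. Hence, for all $t$,
\[
|\la\xi\cdot y,U_s\xi\ra|=|\la U_t\xi\cdot a_tZ_tb_t,U_tU_s\xi\ra|\le C\|R(\zeta_t)U_t\xi\|+C\|R(\zeta_t')U_tU_s\xi\| .
\]
Step 2 follows by averaging over $t$ and applying Lemma \ref{L-thin}.

\emph{Step 3.} Apply Lemma \ref{L-length} to the free product $M\star L(\mathbb Z)$, with $\chi=\varphi'$ and $\psi'=\tilde\varphi$. It shows that $\varphi'=\tilde\varphi\circ\alpha_\varepsilon^{-1}$ has bounded length. By Lemma \ref{L-deform} (2), the state $\varphi$ has bounded length in $N_1\star N_2$. Proposition \ref{P-conj} gives (II).
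\end{proof}

To exclude a change of state on one component we use the amenable absorption theorem of Boutonnet and Houdayer \cite{BH}, in the following form. Let $\mathcal Q$ be an amenable subalgebra with expectation of an amalgamated free product $\mathcal M_1\star_{\mathcal B}\mathcal M_2$. Suppose that $\mathcal Q\cap\mathcal M_1$ is with expectation and does not embed into $\mathcal B$ inside $\mathcal M_1$ in Popa's sense. Then $\mathcal Q\subset\mathcal M_1$.

\begin{lemma}\label{L-absorb}
Let $(M,\psi)=(N_1,\psi_1)\star(N_2,\psi_2)$ be ergodic. Let $\varphi=\theta\circ E_{N_1}$ be an ergodic state that is not unitarily conjugate to $\psi$. Then every amenable $\sigma^\varphi$-invariant subalgebra $Q\subset M$ is contained in $N_1$.
\end{lemma}

\begin{proof}
The continuous core of $M$ is $c(N_1)\star_{\mathcal B}c(N_2)$, where $\mathcal B=L_\psi(\mathbb R)$ \cite{U99}. The algebra $\mathcal A=L_\varphi(\mathbb R)$ lies in $c(N_1)$, because $[D\varphi:D\psi]_t\in N_1$.

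By \cite[Corollary 3.2]{HSV}, if a finite corner of $\mathcal A$ embedded into $\mathcal B$, then $\varphi$ and $\psi$ would have conjugate corners, cut by projections in their centralizers. Both states are ergodic, so they would be unitarily conjugate. Hence $\mathcal A$ does not embed into $\mathcal B$.

The algebra $\mathcal Q=Q\vee\mathcal A$ is the core of $Q$, so it is amenable. Both $\mathcal Q$ and $\mathcal Q\cap c(N_1)$ contain $\mathcal A$, so they have trace preserving expectations, and the latter does not embed into $\mathcal B$. Thus $\mathcal Q\subset c(N_1)$, and $Q\subset M\cap c(N_1)=N_1$.
\end{proof}

\begin{corollary}\label{C-amen}
In the setting of Theorem \ref{T-main}, suppose that both $(M,\varphi)$ and $(M,\psi)$ are free products of amenable algebras. More generally, suppose that $M$ is generated by amenable $\sigma^\varphi$-invariant subalgebras, and also by amenable $\sigma^\psi$-invariant ones. Then $\varphi$ and $\psi$ are unitarily conjugate.
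\end{corollary}

\begin{proof}
Otherwise Lemma \ref{L-absorb} gives $M=M_i$ in case (I), and $M=N_j$ in case (II).
\end{proof}

\begin{corollary}\label{C-kurosh}
Let $\varphi_1,\dots,\varphi_m$ and $\psi_1,\dots,\psi_n$ be ergodic states on $R_\infty$, with $m,n\ge2$. Put $(M,\varphi)=\star_i(R_\infty,\varphi_i)$ and $(N,\psi)=\star_j(R_\infty,\psi_j)$. Assume that {\rm(D)} holds for $(M,\varphi)$, with $x$ and $v$ taken from two different components.

Then every isomorphism $M\to N$ becomes state preserving after composition with an inner automorphism. Moreover, $M\cong N$ if and only if $m=n$ and, after a permutation, $(R_\infty,\varphi_i)\cong(R_\infty,\psi_i)$ for all $i$.
\end{corollary}

\begin{proof}
Group the components on each side into two, separating $x$ from $v$, and apply Corollary \ref{C-amen}. The last assertion for state preserving isomorphisms is \cite[Theorem 1]{U16}.
\end{proof}

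\begin{corollary}\label{C-faw}
Let $M_1,M_2$ be amenable, with ergodic states satisfying {\rm(D)}. Then their free product is not isomorphic to the free Araki--Woods factor of any weakly mixing representation.
\end{corollary}

\begin{proof}
Suppose it is, and let $\psi$ be the free quasi-free state. Splitting the representation into two non-zero parts writes $\psi$ as a free product of ergodic states. In case (II) of Theorem \ref{T-main}, Lemma \ref{L-absorb} shows that $\varphi$ is conjugate to $\psi$, so (I) holds as well. By (I), a unitary conjugate of some $M_i$ is $\sigma^\psi$-invariant. But in a weakly mixing free Araki--Woods factor the only amenable $\sigma^\psi$-invariant subalgebra is $\mathbb C$ \cite{HR}.
\end{proof}

We finish with examples. Let $\nu$ be a non-atomic, compactly supported probability measure on $\mathbb R$, and let $\check\nu$ be its reflection. Consider the quasi-free KMS state $\varphi_\nu$ of the CAR algebra over $L^2(\nu)$, whose one-particle Hamiltonian is multiplication by the variable. Its modular spectral measure off the cyclic vector is absolutely continuous with respect to $\sum_{l\ge1}(\nu+\check\nu)^{*l}$. So $\varphi_\nu$ is ergodic, and its von Neumann algebra is $R_\infty$. The field operators are centered, and their spectra lie in $\pm\operatorname{supp}\nu$.

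Hence a free product of two or more states $\varphi_{\nu_i}$ satisfies (D) in each of the following situations.
\begin{itemize}
\item Every $\hat\nu_i$ decays like a negative power, and two of the supports have upper box dimension less than $1/3$. In this case $\mu^{*k}$ is absolutely continuous for large $k$, and all the states are mixing.
\item Every $\nu_i$ is Ahlfors regular of positive dimension, and two of the dimensions are less than $1/3$. In this case $\dim_H\mu^{*k}\to1$ by \cite{RS}.
\end{itemize}
By Kahane's theorem \cite[Chapter 17]{Ka}, Brownian images of self-similar Cantor measures of dimension $s<1/6$ give measures of the first kind, of dimension $2s$. The modular spectral measure of the resulting state has $\dim_H=2s$. So Corollary \ref{C-kurosh} distinguishes the free powers of these states, for all $s$ and all numbers of components. All of these factors have the usual topology as their $\tau$-invariant.

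\section{Concluding Remarks}

For ergodic states satisfying (D) we have shown the following.
\begin{itemize}
\item The factor determines the free product state, up to a change on one component (Theorem \ref{T-main}).
\item For amenable components it determines the state up to inner automorphisms (Corollary \ref{C-amen}).
\item For copies of $R_\infty$ it determines their number and each given state (Corollary \ref{C-kurosh}).
\end{itemize}

The problem for arbitrary states is not settled here. Condition (D) fails when $\mu$ is absolutely continuous, and the loss of $\log T$ in Proposition \ref{P-bessel} prevents our method from treating all singular spectra. For the same reason we have not computed Shlyakhtenko's invariant \cite{Sh}, which was also asked for in \cite{U11b}.

The three summands in (D), and with them the bound $1/3$ in the examples, come from the two outer letters of $vxv^*$. These letters keep $x$ from merging with the conjugating unitary. We expect that dimension less than $1$ is enough. We also do not know whether, under (D), a change of state on one component can really occur for non-amenable components.

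\end{document}
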